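\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem*{Rem*}{\textsc{Remark}}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}

\title{Nevanlinna's Theorem for Anharmonic Oscillators of Higher Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We extend to equations of higher order Nevanlinna's solution of the inverse monodromy problem for anharmonic oscillators. If the principal symbol is a simple (ADE) singularity, a monodromy datum comes from an equation with polynomial coefficients if and only if it is indecomposable. For the symbol $y^n-x^m$, with $n<m$ coprime and otherwise arbitrary, the least number of apparent singularities needed to realize a generic datum is Arnold's inner modality. The proofs rest on Boutroux curves and, in the ADE case, on cluster algebras.
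\end{abstract}

\section{Introduction}

This paper deals with the inverse monodromy problem for the anharmonic oscillator of order $n$
\begin{equation}\label{eq:osc}
\psi^{(n)}+\sum_{j<n}a_j(x)\psi^{(j)}=0 ,\qquad
y^n+\sum_{j<n}a_j(x)y^j=f(x,y)+\mbox{lower terms}.
\end{equation}
Here $f$ is a fixed quasi-homogeneous polynomial, such as $y^n-x^m$, and all the lower terms are free. The monodromy datum of (\ref{eq:osc}) records, along each ray, which solutions grow more slowly than which. We ask what data occur.

For the cubic oscillator, $f=y^2-x^3$, a datum is a cycle of five points of $\PP^1$ with distinct neighbours, up to M\"obius maps. These cycles form the space $V_5$ on which Masoero \cite{Ma} builds his Y-system and Deformed TBA, and he proposes there to pass to more general oscillators. A basic fact behind that theory is Nevanlinna's theorem of 1932 \cite{Ne,Si}: every point of $V_5$ occurs. This amounts to the existence of poles for every solution of the first Painlev\'e equation \cite{Ma2}. More generally, for $f=y^2-x^m$ a cycle occurs exactly when it contains three distinct points.

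Nevanlinna glues a Riemann surface over $\PP^1$ and uniformizes it. The later extensions of his theorem, such as \cite{GKM,GM}, also rely on projective structures and concern equations of the second order. For $n\geq 3$ this tool is missing. Alley \cite{Al} proved that the monodromy map of certain equations $\psi^{(n)}=P\psi$ is an immersion. Gontsov and Vyugin \cite{GV} gave upper bounds on the number of apparent singularities which suffice to realize given data. Bridgeland and Ruddat \cite{BR} built a combinatorial model of the monodromy map for every ADE diagram, and they interpret it through differential equations in types $A$ and $D$. We know of no earlier description of the image of the monodromy map in type $E$.

We prove two results. Theorem \ref{thm:ade} below states:
\begin{quote}
\emph{If $f$ is a simple singularity, the data of the equations (\ref{eq:osc}) with polynomial coefficients are exactly the indecomposable ones.}
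\end{quote}
Type $A$ is Nevanlinna's theorem. The exceptional types are the equations
\[
\psi'''=P(x)\psi'+Q(x)\psi ,
\]
whose subdominant solutions are points of a projective plane. For them the theorem reads as follows.
\begin{itemize}
\item[$E_6$:] Let $\deg P\leq 2$ and let $Q$ be monic of degree $4$. Every heptagon with no three consecutive vertices collinear occurs.
\item[$E_8$:] Let $\deg P\leq 3$ and let $Q$ be monic of degree $5$. Every octagon with no three consecutive vertices collinear occurs.
\item[$E_7$:] Let $P$ be monic of degree $3$ and let $\deg Q\leq 4$. A cycle of five flags with transverse neighbours occurs, except when its five points are collinear and its five lines are concurrent.
\end{itemize}

Theorem \ref{thm:app} treats equations of every order:
\begin{quote}
\emph{Let $f=y^n-x^m$ with $2\leq n<m$ coprime. The least number of apparent singularities with which a generic datum can be realized is}
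\begin{equation}\label{eq:N}
N(n,m)=\#\left\{(i,j)\in\Z^2:\ i,j\geq 2,\ \tfrac{i}{m}+\tfrac{j}{n}<1\right\}.
\end{equation}
\end{quote}
This number is Arnold's inner modality of $f$ \cite{AGV}. Together the two theorems show that, for such $f$, all data come from polynomial equations if and only if $n=2$ or $(n,m)=(3,4),(3,5)$.

Our substitute for uniformization is a spectral curve with imaginary periods, called a Boutroux curve (see \cite{Be,EO}). Each smooth one gives a torus of monodromy data. This is a version of the non-abelianization of Gaiotto, Moore and Neitzke \cite{GMN}. For exact Lagrangian surfaces such tori and their mutations are known \cite{STWZ,CZ,CN}, and our filtrations are harmonic maps to a building in the spirit of \cite{KNPS}. We construct the tori directly, in the form that the analysis needs. We then show that \emph{every} point of the torus is attained exactly, by a $\db$ variant of the Deift--Zhou method \cite{DZ}. In the ADE case we prove that every cluster torus comes from a Boutroux curve; in types $A$ and $D$ this geometry is familiar from quadratic differentials \cite{BS}. Finally we use the theorem of Castronovo, Gorsky, Simental and Speyer \cite{CGSS}, which identifies the union of the cluster tori.

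Section 2 introduces the space of monodromy data. Section 3 attaches a torus to a Boutroux curve, and Section 4 realizes its points by oscillators. Sections 5 and 6 contain the two main theorems. The results that we quote on Stokes matrices, singularities and cluster algebras are stated in the Appendix.

\section{The space of monodromy data}

Throughout, $f=\prod_{j=1}^n(y-c_jx^\kappa)$ is a polynomial, where $n\geq2$, $\kappa>0$ is rational and the $c_j$ are distinct. We give $x,y$ the weights $1,\kappa$ and put
\[
\rho=1+\kappa,\qquad \mu=(n-1)(n\kappa-1),\qquad I_j(\theta)=\re (c_je^{i\rho\theta}).
\]
Thus $\mu$ is the Milnor number of $f$. A direction $\theta$ is \emph{generic} if the numbers $I_j(\theta)$ are distinct.

\begin{Def}
An oscillator of type $f$ is an equation (\ref{eq:osc}) with rational coefficients, all of whose solutions are entire, such that $a_j$ differs from the coefficient of $y^j$ in $f$ by $o(|x|^{(n-j)\kappa})$ at infinity. Its apparent singularities are the zeros of the Wronskian, counted with multiplicity.
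\end{Def}

An oscillator has no apparent singularities exactly when its coefficients are polynomials.

\begin{Def}
A datum of type $f$ is an $n$-dimensional space $V$ with a complete flag for each generic $\theta \bmod 2\pi$, subject to the following condition. Near every direction $\theta_0$ there is a basis $v_1,\dots,v_n$, called adapted, which gives the flag at $\theta$ when ordered by increasing $I_j(\theta)$. The datum is decomposable if a projector other than $0,1$ preserves all the flags.
\end{Def}

The datum of an oscillator is its space of solutions, filtered by growth along rays (see the Appendix). The functions $I_i-I_j$ have simple zeros. Hence a map which preserves the flags is triangular in adapted bases: its entry from $v_j$ to $v_i$ vanishes unless $i=j$ or $I_i(\theta_0)<I_j(\theta_0)$.

\begin{Rem*}
For $f=y^3-x^m$ the point and the line of the flag change alternately, so a datum is an $(m+3)$-gon with no three consecutive vertices collinear. If $3\nmid m$ it is indecomposable, because a full turn permutes the $I_j$ transitively. For $f=y^3-x^3y$ the order of the $I_j$ is reversed five times, so a datum is a cycle of five flags with transverse neighbours. A decomposition must separate the index with $c_j=0$ from the other two. This gives the exception listed in the Introduction.
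\end{Rem*}

Fix a generic direction $\theta_*$. A \emph{framing} is a choice of a nonzero vector in each graded line of the flag at $\theta_*$. The \emph{space of monodromy data} $\M$ is the set of isomorphism classes of framed data. The \emph{framing torus} $(\C^*)^n/\C^*$ acts on it.

\begin{Lem}\label{lem:M}
\begin{itemize}
\item[(i)] $\M$ is a principal open subset of $\C^{\mu+n-1}$. In particular $\OO(\M)$ is factorial.
\item[(ii)] An indecomposable datum has trivial stabilizer in the framing torus.
\item[(iii)] The datum of an oscillator with polynomial coefficients is indecomposable.
\end{itemize}
\end{Lem}
\begin{proof}
(i) In relation (\ref{eq:stokes}) of the Appendix, the factors of $S$ range over an affine space of dimension $\kappa n(n-1)=\mu+n-1$. By Gauss decomposition, $U_\pm$ and $t$ exist if and only if the leading principal minors of $Sw^{-1}$ are nonzero, and then they are unique.

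(ii) A nontrivial stabilizer gives an automorphism with two distinct eigenvalues. Its spectral projectors preserve the flags.

(iii) Let $E$ be an endomorphism preserving the flags. Since the Wronskian has no zeros, there are entire functions $b_k$ with $E\psi=\sum_{k<n}b_k\psi^{(k)}$ for all solutions. Near any direction, the basis (\ref{eq:asym}) satisfies $E\psi_j/\psi_j=O(1)$ by triangularity. Solving a Vandermonde system we get $b_k=O(|x|^{-k\kappa})$. Hence $E$ is a scalar.
\end{proof}

\section{Boutroux curves and their tori}

\begin{Def}
A curve of type $f$ is $\Sigma=\{F=0\}\subset\C^2$, where $F-f$ is a combination of monomials of weight less than $n\kappa$. It is a Boutroux curve if all periods of $\lambda=y\,dx$ are imaginary. If $\Sigma$ is singular, closed paths are allowed to change branch at the singular points.
\end{Def}

On a Boutroux curve $\re\lambda=dh$ for a continuous function $h$. Let $\pi(x,y)=x$, and call $x$ \emph{special} if $\pi^{-1}(x)$ has fewer than $n$ points. Near any other point there are $n$ sheets $p$, and on them $h$ gives harmonic functions $h_p(x)$. At infinity $h_p=|x|^\rho(I_p(\arg x)/\rho+o(1))$.

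\begin{Def}
A $\Sigma$-filtration of $V$ is a family of functions $\nu_x:V\to\R\cup\{-\infty\}$, with $x$ not special, which locally have the form
\[
\nu_x\Big(\sum_p\alpha_pv_p\Big)=\max\{h_p(x):\alpha_p\neq0\}
\]
for some basis $(v_p)$. We require such a splitting basis near each non-special point, and in a sector at infinity around each direction.
\end{Def}

The splitting bases at infinity are the adapted bases of a datum. Moreover, the classes of the $v_p$ in $\{\nu_x\leq h_p\}/\{\nu_x<h_p\}$ are the flat sections of a rank one local system on $\Sigma$ minus the special fibres. We call it the \emph{graded} local system.

\begin{Lem}\label{lem:rigid}
An isomorphism between the data of two $\Sigma$-filtrations carries one filtration to the other. In particular it identifies the graded local systems.
\end{Lem}
\begin{proof}
For such an isomorphism $E$, put $d(x)=\max_{v\neq0}(\nu'_x(Ev)-\nu_x(v))$. In splitting bases, $d=\max\{h_q-h_p:E_{qp}\neq0\}$. So $d$ is subharmonic off the special points and bounded near them, and it extends subharmonically to $\C$. By triangularity $d\leq0$ near infinity. Hence $d\leq0$ everywhere. The same applies to $E^{-1}$.
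\end{proof}

Let now $\Sigma$ be smooth. It is a Milnor fibre of $f$, so it is connected and $H_1(\Sigma)=\Z^\mu$. Let $P$ be the fibre over a distant point of the ray $\theta_*$, and put
\[
\Gamma=H_1(\Sigma,P)\simeq\Z^{\mu+n-1},\qquad T_\Sigma={\rm Hom}(\Gamma,\C^*).
\]
A point of $T_\Sigma$ is a rank one local system $\LL_0$ on $\Sigma$, trivialized on $P$. We write $Y_\gamma$, $\gamma\in\Gamma$, for its holonomies. We write $\LL$ for its tensor product with the local system of $\sqrt{F_y}$, the square roots on $P$ being fixed.

\begin{Thm}\label{thm:torus}
Let $\Sigma$ be a smooth Boutroux curve. There is a unique morphism $T_\Sigma\to\M$ which sends each $\LL_0$ to the framed datum of a $\Sigma$-filtration with graded local system $\LL$. It is an open embedding. It is locally constant as $\Sigma$ moves among smooth Boutroux curves.
\end{Thm}
\begin{proof}
We first build a filtration near a special point $a$. It is a direct sum over the points of $\pi^{-1}(a)$, and an unramified point contributes the stalk of $\LL$. At a point of ramification index $k\geq2$, write $\Sigma$ as $x=X(y)$, with $y$ in a small disc. Let $dS=\lambda$ and $\re S=h$, and put
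\begin{equation}\label{eq:phase}
\Phi(x,y)=S(y)+y\,(x-X(y)).
\end{equation}
For $x\neq a$ near $a$, the critical points of $\Phi(x,\cdot)$ are the $k$ points above $x$. They are nondegenerate, and $\Phi=S$ there. Mark a boundary point of the disc in each of the $k+1$ valleys of $\re\Phi(a,\cdot)$. Contours between marked points span a $k$-dimensional space. On this space let $\nu_x$ be the infimum of $\max\re\Phi(x,\cdot)$ over the representatives of a class. The steepest descent contours of $e^{i\alpha}\Phi(x,\cdot)$, for a small generic $\alpha$, form a splitting basis near $x$. Their orientations form the local system of $\sqrt{\Phi_{yy}}=\sqrt{F_y/F_x}$. After tensoring with $\LL_0$, the graded local system is therefore $\LL$.

Lemma \ref{lem:glue} below glues these models and gives a morphism $T_\Sigma\to\M$. It is injective by Lemma \ref{lem:rigid}. Both varieties are smooth of the same dimension, so it is an open embedding. The images of two such morphisms meet in a dense open set, where their inverses agree by Lemma \ref{lem:rigid}. This proves uniqueness.

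If we pass to a nearby Boutroux curve, the functions $h_p$ change by at most a small multiple of $(1+|x|)^\rho$, and the bases of contours persist on the collars of Lemma \ref{lem:glue}. Hence the same connection $\nabla+A$ serves for the new curve, and the datum does not change.
\end{proof}

\begin{Lem}\label{lem:glue}
Let $\Sigma$ be a Boutroux curve, possibly singular, and let $(\LL,\nabla)$ be a rank one local system off the special fibres. Suppose that near each special point $a$ we are given a filtration of a space $V_a$ with graded local system $\LL$. Then outside small discs $\Delta_a$ there is a smooth flat connection $\nabla+A$ on $\pi_*\LL$ with the following properties.
\begin{itemize}
\item[(i)] The entry $A_{qp}:\LL_p\to\LL_q$ is supported where $h_p-h_q\geq\e(1+|x|)^\rho$, for some $\e>0$. For large $|x|$ we have $A=A(\theta)d\theta$ in flat frames.
\item[(ii)] The monodromy is trivial. On the space $V$ of flat sections $\sigma$, the formula $\nu_x(\sigma)=\max\{h_p(x):\sigma_p(x)\neq0\}$ defines a filtration with graded local system $\LL$. On a collar of $\partial\Delta_a$ it is identified with that of $V_a$.
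\item[(iii)] If $\LL$ and the local models depend on parameters through Laurent polynomials, so does the resulting framed datum.
\end{itemize}
\end{Lem}
\begin{proof}
Cover a closed annulus around $a$ by finitely many open sets with splitting bases. Each basis is a flat isomorphism $V_a\to\pi_*\LL$. Two of them differ by the identity plus entries $(q,p)$ with $h_q<h_p$; the inequality is strict because $h_p-h_q$ is harmonic and not constant. Averaging with a partition of unity gives a smooth isomorphism $\sigma$. Put $A=-(\nabla\sigma)\sigma^{-1}$, and cut it off near the outer edge of the annulus. The entries of $A$ and of its curvature are supported where $H:=h_p-h_q>\e$, for some $\e>0$.

We now remove the curvature. Regard $H$ as a harmonic function on the compact surface of pairs of distinct sheets over $\{|x|\leq R\}\setminus\bigcup\Delta_a$. We claim that each component of each set $\{H>c\}$ reaches the circle $|x|=R$, at a point where $I_p-I_q>\frac12|c_p-c_q|$.

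Indeed, the maximum of $H$ on the component lies on the boundary. Near $a$ put
\[
G=(x-a)(y_p-y_q)\sim C(x-a)^s,\qquad s>0 .
\]
In polar coordinates centred at $a$ we have $r\partial_rH=\re G$, $\partial_\theta H=-\im G$ and $\partial_\theta^2H=-\re((s+o(1))G)$. At a local maximum of $H$ along a small circle we thus have $G>0$, so $H$ increases outwards. Hence the maximum lies on $|x|=R$. The same computation at infinity shows that $(c_p-c_q)x^\rho$ is almost positive there if $R$ is large. This proves the claim.

Suppose that the curvature has compact support in the interior of the surface and in $\{H>k\e\}$. Cut it into small pieces by a partition of unity. Join each piece, inside $\{H>k\e\}$, by a thin tube to a point given by the claim, and continue the tube to infinity as a narrow sector. Each piece equals $-\nabla$ of a $1$-form which is supported in its tube and has the form $\beta(\theta)d\theta$ near $|x|=R$ and beyond. Add the sum $B$ of these forms to $A$. The new curvature is $A\wedge B+B\wedge A+B\wedge B$. It has compact support in the interior and in $\{H>(k+1)\e\}$. Its diagonal vanishes, since the entries $(q,p)$ and $(p,q)$ have disjoint supports. As $H$ is bounded on the surface, the curvature is zero after finitely many steps. This gives (i), with a smaller $\e$.

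On thin collars $A$ has not changed. So the monodromy around each $\Delta_a$ is trivial, and hence all monodromy is. Near a given point, or a given direction at infinity, $A$ is strictly triangular for the order of the $h_p$, respectively of the $I_p$, at that point or direction. A unipotent fundamental solution is then a splitting basis, which gives (ii).

The tubes and the scalar forms can be chosen independently of the parameters. Parallel transport for a strictly triangular connection is a finite sum of iterated integrals. This gives (iii).
\end{proof}

From now on we view $T_\Sigma$ as a subset of $\M$. The framing torus acts on it as the subgroup ${\rm Hom}(\Gamma/H_1(\Sigma),\C^*)$. Up to signs and inversion, the entries of the formal monodromy $t$ in (\ref{eq:stokes}) are the holonomies along the $n$ arcs above a large circle. These arcs span a lattice of rank $n-1$ in $\Gamma$. Therefore
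\begin{equation}\label{eq:units}
{\rm rank}\ \OO(\M)^*/\C^*\geq n-1 .
\end{equation}

\section{Construction of the oscillators}

Let $\bar\Sigma$ be the smooth compactification of $\Sigma$. A collection $G$ of meromorphic germs at the points at infinity defines a class in $H^1(\bar\Sigma,\OO)$. Let $\mathcal V$ be the space of the classes with $G=o(|x|^\rho)$, and let $N(\Sigma)$ be its codimension.

\begin{Thm}\label{thm:real}
Let $\Sigma$ be a smooth Boutroux curve whose periods over a basis of $H_1(\Sigma)$ are linearly independent over $\Q$. Then every point of $T_\Sigma$ is the datum of an oscillator with at most $N=N(\Sigma)$ apparent singularities.
\end{Thm}
\begin{proof}
Fix $\LL_0$, and take $V$ and $A$ from the proof of Theorem \ref{thm:torus}.

\emph{Step 1: the WKB function.} The holomorphic differentials on $\bar\Sigma$ which annihilate $\mathcal V$ form a space of dimension $N$. Choose a divisor $D$ of $N$ distinct points above the interior of the discs $\Delta_a$, such that no nonzero differential of this space vanishes on $D$. By Serre duality,
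\begin{equation}\label{eq:onto}
\mathcal V\to H^1(\bar\Sigma,\OO(D))\quad\mbox{is onto.}
\end{equation}
Let $G_\tau=o(|x|^\rho)$ be a finite dimensional linear family of germs whose classes span $\mathcal V$. Let $\chi(x)$ be a cut-off function, supported near infinity and equal to $1$ for large $|x|$.

Differentials with at most simple poles at infinity realize all real parts of periods on $\Sigma$. So there is a differential $\eta$, with simple poles of residue $1$ on $D$, at most simple poles at infinity and no other poles, such that $\exp\int\eta$ has the monodromy of a section of $\LL_0^*$ up to a unitary character. By Kronecker's theorem, along some sequence $\hbar\to0^+$ the monodromy of $\exp(\hbar^{-1}\int\lambda)$ compensates this character in the limit. We absorb the remaining error by a smooth closed form $\zeta=\zeta_\hbar\to0$. We take $\zeta$ in a fixed finite dimensional space of forms which vanish on the $y$-discs and above the discs $\Delta_a$ and their collars, and are multiples of $dx/x$ near each end. Then
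\[
\Psi=F_y^{-1/2}\exp\Big(\hbar^{-1}\!\int\lambda+\int(\eta+\zeta)+\chi G_\tau\Big),\qquad \re\int\lambda=h,
\]
is a smooth section of $\LL^*$.

\emph{Step 2: approximate solutions.} Let $\mathcal E=\pi_*\OO(D)$, a vector bundle on $\PP^1$. To a section $e$ of $\mathcal E$ we attach a function $Je:\C\to V^*$. Outside the discs put
\[
(J^{\rm out}e)(\sigma)=\sum_pe_p\Psi_p\sigma_p .
\]
Since $\nabla\sigma=-A\sigma$, we have
\begin{equation}\label{eq:dbar}
\db(Je)=J\big(\db e+(G_\tau\db\chi)e+\alpha e\big)
\end{equation}
for $J=J^{\rm out}$, where $(\alpha e)_p=\zeta^{0,1}_pe_p-\sum_qe_q\Psi_qA^{0,1}_{qp}\Psi_p^{-1}$. By Lemma \ref{lem:glue}(i), the coefficients of the last sum are $O(\exp(-\e(1+|x|)^\rho/2\hbar))$ for $|\tau|\leq1$.

Near $\Delta_a$ take a holomorphic frame $e_1,\dots,e_n$ of $\mathcal E$ over $\C$. For a contour $\sigma$ of the local model put
\[
(J^{\rm in}e_k)(\sigma)=\frac1{\sqrt{2\pi\hbar}}\int_\sigma e^{\Phi(x,y)/\hbar}\,e_k(y)\,e^{\int(\eta+\zeta)}\frac{dy}{\sqrt{-F_x}} ,
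\]
with $\Phi$ as in (\ref{eq:phase}). On an unramified sheet use $e_k\Psi$. These functions are holomorphic in $x$, because the zeros of $\exp\int\eta$ cancel the poles of $e_k$. Extend $J^{\rm in}$ linearly over functions of $x$.

On the collar, the saddle point method in a basis of steepest descent contours gives $J^{\rm in}=J^{\rm out}\circ(1+O(\hbar))$. By Cauchy's estimates this holds in the $C^1$ norm. Interpolate between the two with a cut-off function on the collar. We obtain a map $J$ over all of $\C$ which satisfies (\ref{eq:dbar}), with $\alpha=0$ on the discs. The form $\alpha$ is holomorphic in $\tau$, and it tends to $0$ uniformly on $\PP^1\times\{|\tau|\leq1\}$ as $\hbar\to0$.

\emph{Step 3: exact solutions.} Consider the holomorphic map
\[
(e,\tau)\mapsto\db e+(G_\tau\db\chi)e+\alpha e
\]
from $W^{1,4}(\mathcal E)\times\{|\tau|<1\}$ to the $\mathcal E$-valued $(0,1)$-forms of class $L^4$. For $\alpha=0$ it vanishes at $(1,0)$. Its derivative there is onto by (\ref{eq:onto}), since the cokernel of $\db$ is $H^1(\bar\Sigma,\OO(D))$. By the implicit function theorem, for small $\hbar$ the map has a zero $(e,\tau)$ close to $(1,0)$. The functions $\psi_\sigma=(Je)(\sigma)$, $\sigma\in V$, are then entire.

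\emph{Step 4: the equation.} The section $e$ is continuous on $\PP^1$ and close to $1$. So in a sector around any direction, a splitting basis of $V$ gives functions
\[
\psi_p=(C_p+o(1))\Psi_p,\qquad C_p\neq0 .
\]
By Cauchy's estimates, $\psi_p^{(k)}/\psi_p=(c_px^\kappa/\hbar)^k+o(|x|^{k\kappa})$. The Wronskian $W$ is thus asymptotic to a nonzero multiple of $x^{\kappa n(n-1)/2}\prod_p\Psi_p$.

In this product the factors $F_y^{-1/2}$ cancel the power of $x$. The traces of $\int\lambda$ and of $G_\tau$ are polynomials up to bounded terms. The trace of $\eta$ is $Ndx/x+O(x^{-2})dx$. The trace of $\zeta$ vanishes near infinity, by Stokes' theorem. Hence $We^{-Q}=O(|x|^N)$ for some polynomial $Q$, and $W$ has at most $N$ zeros.

The coefficients of the monic equation solved by the $\psi_\sigma$ are meromorphic, with poles only at the zeros of $W$. The asymptotics above show that they are rational and that, after the substitution $x\to\hbar^{1/\rho}x$, the equation has type $f$. They also show that its datum is the given one.
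\end{proof}

\section{Simple singularities}

In this section $f$ is one of the polynomials
\begin{gather*}
A_k:\ y^2-x^{k+1},\qquad D_k:\ y^{k-1}-x^2y\quad(k\geq4),\\
E_6:\ y^3-x^4,\qquad E_7:\ y^3-x^3y,\qquad E_8:\ y^3-x^5 .
\end{gather*}

\begin{Thm}\label{thm:ade}
A datum of type $f$ is the datum of an oscillator with polynomial coefficients if and only if it is indecomposable.
\end{Thm}

Necessity is Lemma \ref{lem:M}(iii). For sufficiency we show that $N(\Sigma)=0$, and that the tori $T_\Sigma$ cover the indecomposable data.

\subsection{Periods near a singular curve}

Let $\phi_1,\dots,\phi_\mu$ be a monomial basis of $\C[x,y]/(f_x,f_y)$. Since $f$ is simple, their weights are less than $n\kappa$. Put
\[
F=f+\sum u_i\phi_i,\qquad\Sigma_u=\{F=0\},\qquad Z(\gamma)=\oint_\gamma\lambda .
\]
We call this the \emph{standard family} of $f$. For every $u$ the $\phi_i$ are a basis of $\C[x,y]/(F_x,F_y)$. The scaling $(x,y)\to(tx,t^\kappa y)$ acts on $u$ and multiplies $Z$ by $t^\rho$. We write $\mu(\Sigma_u)$ for the sum of the Milnor numbers $\mu_p$ of the singular points $p$ of $\Sigma_u$.

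\begin{Lem}\label{lem:local}
Let $\Sigma_*=\Sigma_{u_*}$ and $k=\mu-\mu(\Sigma_*)$. Near $u_*$ there are holomorphic coordinates $v_p\in\C^{\mu_p}$, $w\in\C^k$ with the following properties.
\begin{itemize}
\item[(i)] Near $p$, in area preserving coordinates $(\tilde x,\tilde y)$, the curve $\Sigma_u$ is the member $v_p$ of the standard family of the singularity $p$. In particular the periods over the cycles near $p$ are those of this member.
\item[(ii)] Let $\gamma_1,\dots,\gamma_k$ lift a basis of $H_1(\Sigma_*)$. Then $Z(\gamma_j)=w_j+\sum_pr_{jp}(v_p)$, where $r_{jp}$ is a sum of integrals of $\tilde y\,d\tilde x$ along arcs of that member with ends over a fixed $\tilde x\neq0$.
\item[(iii)] If $u_*\neq0$, then $k\geq1$ and $\Sigma_*$ has a nonzero period.
\end{itemize}
\end{Lem}
\begin{proof}
The maps $v_p$ come from fact (S1) of the Appendix. The $\phi_i$ span $\C[x,y]/(F,F_x,F_y)$. Hence $v=(v_p)$ is a submersion, and $Q=\sum\dot u_i\phi_i$ is tangent to $\{v=0\}$ exactly when $Q\in(F,F_x,F_y)$.

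A nearby smooth curve is obtained from $\Sigma_*$ by inserting Milnor fibres, so $H_1(\Sigma_*)$ has rank $k$. Cut $\gamma_j$ into arcs near the singular points and arcs away from them. Near $p$, the form $\lambda-\tilde y\,d\tilde x$ is the differential of a holomorphic function. This gives the formula in (ii) with $w_j$ holomorphic.

Let $Q$ be tangent to $\{v=0\}$, and suppose that $dw_j(Q)=-\oint_{\gamma_j}Q\,dx/F_y$ vanishes for all $j$. Near $p$ this deformation is generated by a Hamiltonian vector field. So $Q\,dx/F_y$ is there the restriction of the differential of a holomorphic function of $x,y$. It follows that $Q\,dx/F_y=dG$ for a holomorphic function $G$ on the singular curve $\Sigma_*$, with $G=o(|x|^\rho)$.

Write $G=\sum_{j<n}G_j(x)y^j$ with $G_j$ entire. A Vandermonde system shows that $G$ is a polynomial of weight less than $\rho$. Now $Q\equiv G_xF_y-G_yF_x$ modulo $F$. Both sides have weight less than $n\kappa$, so they are equal. Thus $Q\in(F_x,F_y)$, and $Q=0$. This proves that $(v,w)$ are coordinates.

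For (iii) take $Q=n\kappa F-xF_x-\kappa yF_y$, which is nonzero if $u_*\neq0$. It is tangent to $\{v=0\}$, and $dw_j(Q)=\rho Z(\gamma_j)$.
\end{proof}

For a smooth curve the lemma says that the periods are local coordinates, that is, the forms $\phi_i\,dx/F_y$ span $H^1(\Sigma,\C)$. The combinations without residues then span $H^1(\bar\Sigma,\C)$. Their images in $H^1(\bar\Sigma,\OO)$ are the classes of their primitives at infinity, which are $o(|x|^\rho)$. Hence
\begin{equation}\label{eq:N0}
N(\Sigma)=0 .
\end{equation}

\subsection{Chambers}

A \emph{chamber} is a connected component $C$ of the set of $u$ for which $\Sigma_u$ is a smooth Boutroux curve. By Theorem \ref{thm:torus}, all curves of $C$ give the same torus $T_C\subset\M$. Since the embedding is locally constant and injective, $\Gamma$ has no monodromy over $C$. We therefore have a local diffeomorphism
\[
\Pi=\im Z:C\to H^1(\Sigma,\R)=\R^\mu .
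\]

In type $A_k$ the image lies in a simplicial cone. To see this, take $h$ odd in $y$. Its zero set in the $x$-plane is a graph with $k+1$ trivalent vertices and $k+3$ ends. It has no cycles by the maximum principle, so it is a tree with $k$ finite edges. The cycles around these edges form a basis of $H_1(\Sigma)$. They vary continuously in $C$, and their periods do not vanish.

\begin{Lem}\label{lem:convex}
There are finitely many chambers. For each of them the following holds.
\begin{itemize}
\item[(i)] $\Pi$ embeds $C$ as a dense open subset of a closed convex polyhedral cone $K$. The parameter $u$ extends continuously to $K$. For small $u$, so do the integrals of $\lambda$ along arcs with ends over a fixed $x\neq0$.
\item[(ii)] Let $\xi\in K\setminus0$ correspond to the curve $\Sigma_*$. Near $\xi$ the cone $K$ coincides with $\prod_pK_p\times\R^k$. Here $K_p$ is the cone of a chamber of the singularity $p$, and the factor $K_p$ records the periods near $p$.
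\end{itemize}
\end{Lem}

By (ii) and Lemma \ref{lem:local}(iii), the points of $K$ with $\mu(\Sigma_u)=j$ form a submanifold of codimension $j$, along which the singularities are locally constant. For $j=1$ these points lie in the interior of facets, and the vanishing cycle is normal to the facet.

\begin{proof}
We use induction on $\mu$. Let $u_*\neq0$ be a limit of smooth Boutroux curves. By Lemma \ref{lem:local}, the smooth Boutroux curves near $u_*$ are given by
\[
v_p\in C_p,\qquad \re w_j=-\re\sum_pr_{jp}(v_p),
\]
for the finitely many choices of chambers $C_p$. By induction $v_p$ and $r_{jp}$ extend continuously to $K_p$. Complete each of these pieces by letting $v_p$ range over $K_p$. Then $\Pi$ maps the completed piece homeomorphically onto a neighbourhood of a point of $\prod K_p\times\R^k$. We may take this neighbourhood convex and, by Lemma \ref{lem:local}(iii), disjoint from the origin. The smooth curves fill its interior up to codimension two. So they are connected, and the added points belong to the completion of a chamber for the Euclidean length metric pulled back by $\Pi$.

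Finitely many pieces cover the smooth Boutroux curves on a sphere in $u$-space. By scaling, there are finitely many chambers. Moreover the set $S=\{|\Pi|=1\}$ in the completion of $C$ is compact and connected, and $\Pi$ maps it locally isometrically onto open parts of convex spherical polyhedra.

If $\mu\leq2$, the type is $A$. Then $S$ is a point, or it is immersed in an arc shorter than $\pi$, so it is embedded. Let $\mu\geq3$. By local convexity a shortest path in $S$ is mapped to an arc of a great circle, and it avoids the boundary if its ends do. As $\dim S\geq2$, an interior great arc longer than $\pi$ can be shortened. So $S$ has diameter at most $\pi$. It follows that $\Pi$ is injective on $S$ and that the cone over its image is convex. This gives $K$ and (ii).

Integrals along arcs are continuous on $K\setminus0$, because the formula of Lemma \ref{lem:local}(ii) applies to arcs as well. To treat the origin, write $u$ as a point of $S$ scaled by $t\to0$, and cut the arc at $|x|=Rt$ with $R$ large. The inner part is $O(t^\rho)$. The two outer parts can be taken radial, and they converge by dominated convergence.
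\end{proof}

Call a chamber \emph{pointed} if its cone contains no line. In type $A$ all chambers are pointed. A Boutroux curve with a single node has a chamber on each side, one for each sign of the vanishing period. We call these chambers \emph{adjacent}.

\begin{Lem}\label{lem:pointed}
There is a pointed chamber. A chamber adjacent to a pointed one is pointed.
\end{Lem}
\begin{proof}
The one-nodal points of a facet fill its interior up to codimension two, so they are connected. They therefore make up a connected component of the manifold of one-nodal Boutroux curves with a chosen side. Changing the side identifies the facet linearly with a facet of the adjacent chamber. A cone with a pointed facet is pointed. This proves the second statement.

\emph{A claim for $D_4$: no cone $K$ contains a line $\R\xi$ such that the curve at $\xi$ is a triangle of lines.} Otherwise $K=\R\xi\times\R_{\geq0}^3$. Take a two-dimensional face, which is a half-plane. All singularities at nonzero points of $K$ are of type $A$, so their cones are pointed. By Lemma \ref{lem:convex}(ii), every curve in the open half-plane has exactly two nodes.

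Such a cubic is the union of a line and a conic. After an affine change of coordinates which preserves the periods, it is $(xy-a)(x+y-c)=0$ with $a\neq0$ and $c^2\neq4a$. Its periods are generated by
\[
2\pi ia\qquad\mbox{and}\qquad b=\int_{2\sqrt a}^c\sqrt{z^2-4a}\,dz .
\]
On a line parallel to $\xi$, the number $a$ is a real constant and $b$ runs through all of $i\R$. So $c$ moves in the tree $\{\re b=0\}$ and avoids its two vertices. This is impossible, since every edge of the tree reaches a vertex at a finite value of $b$.

\emph{The general case.} We may assume that $f$ is not of type $A$. Take the real curve with $\delta$ nodes given by fact (S2). Its periods are the areas of its $\mu-\delta$ bounded regions. After scaling by $t^\rho=i$ it is a Boutroux curve. It lies in the interior of a face $\Theta$, of dimension $\mu-\delta$, of some cone $K$. For $D_4$ this face is a ray by the claim, so $K$ is pointed. In the other cases $\dim\Theta\geq2$.

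Let $\Omega$ be the component of the $\delta$-nodal points of $\Theta$ which contains our curve. The real $\delta$-nodal curves near it also form a manifold of dimension $\mu-\delta$, and their periods are real. So the rescaled real curves are open and closed in $\Omega$. The areas, which are linear coordinates on $\Theta$, therefore do not vanish on $\Omega$.

Suppose that $K$ contains a line. The parallel line through a generic point of $\Omega$ lies in $\Theta$, and it must leave $\Omega$ at some first point $\xi$. By genericity $\xi\neq0$ and $\sum\mu_p\leq\delta+1$ there. Let $k_p$ nodes collapse to the singular point $p$. Then $\sum k_p=\delta$ and $k_p\leq\delta_p\leq\mu_p$, where $\delta_p$ is the delta invariant. If $\sum\mu_p=\delta$, all points are nodes and $\xi\in\Omega$. So $\sum(\mu_p-k_p)=1$.

The singularities change along our line at $\xi$. Hence the line projects onto a full line in some $K_p$, and $p$ is not of type $A$. The only other simple singularity with $\mu_p-\delta_p\leq1$ is $D_4$, and then $k_p=3$. This contradicts the claim.
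\end{proof}

\subsection{Crossing a wall}

\begin{Lem}\label{lem:wall}
Let $C,C'$ be adjacent along a facet with vanishing cycle $\gamma_0$. For a suitable identification of the two lattices $\Gamma$, the coordinates of $T_C$ and $T_{C'}$ are related by
\begin{equation}\label{eq:mut}
Y'_\gamma=\pm Y_\gamma\,(1\pm Y_{\gamma_0})^{\pm\langle\gamma,\gamma_0\rangle}.
\end{equation}
Here $\langle\,,\rangle$ is the intersection pairing, and the last two signs do not depend on $\gamma$.
\end{Lem}
\begin{proof}
We can choose a one-nodal curve $\Sigma_*$ of the facet with $F_{yy}\neq0$ at the node. This is clear for $n=2$. For $n\geq3$ the monomials $1,x,y$ are among the $\phi_i$. So the pairs formed by $u$ and a singular point of $\Sigma_u$ are an affine bundle over $\C^2$, on which $F_{yy}\not\equiv0$. The facet is maximal totally real in this bundle, so $F_{yy}$ does not vanish identically on it.

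Two sheets $y_\pm$ meet at the node. For nearby curves there is a local coordinate $z$ with $(y_+-y_-)^2dx^2=(z^2-a)dz^2$, by fact (S3). As $Z(\gamma_0)$ is a nonzero real multiple of $ia$, the number $a$ is real, with opposite signs in $C$ and $C'$. The set $h_+=h_-$ cuts a small disc into four regions, which we number cyclically. In $C$ the regions $1,3$ share a short edge, and in $C'$ the regions $2,4$ do.

Take four lines $\ell_k=\C v_k$ in $\C^2$ with $\ell_k\neq\ell_{k+1}$. On region $k$ let $\nu_x=\min h_\pm$ on $\ell_k\setminus0$, and $\nu_x=\max h_\pm$ off $\ell_k$. This is a local filtration for $\Sigma_*$. It is also one for the curves of $C$ if $\ell_1\neq\ell_3$, and for the curves of $C'$ if $\ell_2\neq\ell_4$. Across an edge between regions $k$ and $l$, the graded local system is given by $\ell_k\simeq\C^2/\ell_l$ and $\ell_l\simeq\C^2/\ell_k$.

Write $[kl]=\det(v_k,v_l)$. The monodromy around a ramification point is $\frac{[12][31][23]}{[32][21][13]}=-1$, as required. The monodromy around the neck is
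\[
M=\frac{[12][34]}{[32][14]} .
\]
The vectors $(1,0),(1,1),(0,1),(M,1)$ realize every $M\in\C^*$ with $\ell_1\neq\ell_3$. For them $\ell_2\neq\ell_4$ exactly when $M\neq1$. Transport through the neck sends $v_1$ to $\frac{[13]}{[23]}v_2$ in $C$, and to $\frac{[14]}{[24]}v_2$ in $C'$. By the Pl\"ucker relation, the ratio of the two factors is $1-M$.

Now start from a point of $T_C$, so that $M=\pm Y_{\gamma_0}$ for a suitable orientation. Apply Lemma \ref{lem:glue} to $\Sigma_*$, using this model at the node and the earlier models elsewhere. The resulting connection also serves for the nearby curves of $C$ and, if $M\neq1$, of $C'$. By the uniqueness in Theorem \ref{thm:torus}, its datum is the given point. For a generic point this datum lies in $T_{C'}$. By Lemma \ref{lem:rigid}, its coordinates there are the holonomies of the second graded local system. The two local systems differ only by the factor $1-M$ across the neck, which gives (\ref{eq:mut}).
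\end{proof}

\subsection{Proof of Theorem \ref{thm:ade}}

Let $C$ be pointed, let $\Theta$ be a facet of its cone with vanishing cycle $\gamma_\Theta$, and let $C'$ be the adjacent chamber. The class $\gamma_\Theta$ is nonzero and is represented by a simple closed curve. Since $P$ meets every end of $\Sigma$, some element of $\Gamma$ has intersection number $1$ with it.

By (\ref{eq:mut}), $T_{C'}\setminus T_C$ is the irreducible hypersurface $1\pm Y_{\gamma_\Theta}=0$ of $T_{C'}$. Its closure $D_\Theta$ is a component of $\M\setminus T_C$. We orient $\gamma_\Theta$ so that
\begin{equation}\label{eq:ord}
\ord_{D_\Theta}Y_\gamma=\langle\gamma,\gamma_\Theta\rangle .
\end{equation}
The characters which restrict to nonzero constants on $D_\Theta$ are the powers of $Y_{\gamma_\Theta}$. If $c$ is the value of $Y_{\gamma_\Theta}$ there, then $\OO(T_{C'})$ is spanned by the functions
\begin{equation}\label{eq:intr}
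Y_\gamma\,(Y_{\gamma_\Theta}-c)^{-\ord_{D_\Theta}Y_\gamma}.
\end{equation}

A pointed cone has at least $\mu$ facets, and their normals are pairwise non-proportional. By (\ref{eq:ord}) they give distinct divisors. On the other hand $\OO(\M)$ is factorial, so the number of components of $\M\setminus T_C$ is ${\rm rank}\,\Gamma-{\rm rank}\,\OO(\M)^*/\C^*$. By (\ref{eq:units}) this is at most $\mu$. So the cone is simplicial, and its facets give all the components $D_1,\dots,D_\mu$. Call their cycles $\gamma_1,\dots,\gamma_\mu$.

Choose equations $z_i\in\OO(\M)$ of the $D_i$, and a basis $z_{\mu+1},\dots,z_{\mu+n-1}$ of the units modulo constants. These are coordinates of $T_C$. By (\ref{eq:ord}), the classes of $z_1,\dots,z_\mu$ in $\Gamma$ are dual to the $\gamma_k$. So the $\gamma_k$ are a basis of $H_1(\Sigma,\Z)$. Write
\[
Y_{\gamma_k}={\rm const}\cdot\hat y_k,\qquad\hat y_k=\prod_iz_i^{b_{ik}} .
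\]
The matrix $(b_{ik})$ has rank $\mu$, and $b_{ik}=\langle\gamma_k,\gamma_i\rangle$ is skew-symmetric for $i\leq\mu$. Rescale the $z_i$ so that $\hat y_k=-1$ on $D_k$ for all $k$.

We have obtained a seed. By (\ref{eq:intr}), its $\mu$ mutations have the tori of the adjacent chambers as their cluster tori. Together with $T_C$ these cover $\M$ up to codimension two. By fact (C1), $\OO(\M)$ is the upper cluster algebra of the seed.

\emph{Every cluster torus is the torus of a pointed chamber.} Suppose that this holds for some seed. Its $\mu$ mutated tori meet $\mu$ distinct components of the complement of its torus, along the hypersurfaces $1+\hat y_k=0$. There are only $\mu$ components. So each hypersurface is irreducible and gives one $D_\Theta$. Thus $\hat y_k$ is a primitive character, up to a scalar, and is constant on $D_\Theta$. By (\ref{eq:intr}), the $k$-th mutated torus is that of the adjacent chamber. This chamber is pointed by Lemma \ref{lem:pointed}, and the induction goes on.

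\emph{The cluster algebra is of finite type.} In every seed $b_{ik}=\pm\langle\gamma_k,\gamma_i\rangle$ for two facets of a simplicial cone. At a generic point of their intersection the curve has two nodes or one cusp. In the first case the two cycles are disjoint. In the second they belong to the two facets of an $A_2$ chamber, so they are a basis of the homology of a punctured torus. Hence $|b_{ik}|\leq1$, and fact (C2) applies.

The group of cluster automorphisms consists of the translations of $T_C$ which fix all $Y_{\gamma_k}$. Since the $\gamma_k$ generate $H_1(\Sigma,\Z)$, it is the framing torus. By Lemma \ref{lem:M}(ii) and fact (C3), an indecomposable datum lies in a cluster torus, hence in some $T_C$. The set $\Pi(C)$ is open, so $C$ contains a curve with rationally independent periods. Theorem \ref{thm:real} and (\ref{eq:N0}) now give an oscillator with this datum and no apparent singularities. \qed

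\begin{Rem*}
Multiplying the solutions by the exponential of a polynomial of degree less than $\rho$ does not change the datum. In this way we remove the term $\psi^{(n-1)}$ and obtain the three statements of the Introduction.
\end{Rem*}

\section{Apparent singularities}

In this section $f=y^n-x^m$, with $2\leq n<m$ coprime, so that $\mu=2g=(n-1)(m-1)$. Let $N=N(n,m)$ be as in (\ref{eq:N}).

\begin{Thm}\label{thm:app}
\begin{itemize}
\item[(i)] Every point of a nonempty Zariski open subset of $\M$ is the datum of an oscillator with at most $N$ apparent singularities.
\item[(ii)] The data of the oscillators with fewer than $N$ apparent singularities form a set of measure zero.
\end{itemize}
\end{Thm}
\begin{proof}
(i) Let $\Sigma$ be the curve of Lemma \ref{lem:exist} below. It has one point at infinity, where $x$ and $y$ have poles of orders $n$ and $m$. So $\mathcal V$ is spanned by the polar parts of order less than $n+m$. Its annihilator consists of the holomorphic differentials which vanish at infinity to order at least $n+m-1$.

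The form $x^{i-2}y^{j-2}dx/F_y$, with $i,j\geq2$, has order $nm-ni-mj+n+m-1$ at infinity. Those of nonnegative order are a basis of the holomorphic differentials, and their orders are distinct. Since $ni+mj\neq nm$, we get $N(\Sigma)=N$. Theorem \ref{thm:real} applies to the open set $T_\Sigma$.

(ii) Multiply the solutions by the exponential of a polynomial, and translate $x$. This removes from the polynomial part of the symbol the terms containing $y^{n-1}$ and the term $x^{m-1}$, and it does not change the datum. There remain the monomials $x^iy^j$ with $i\leq m-2$, $j\leq n-2$ and $ni+mj<nm$. The substitution $(i,j)\to(m-i,n-j)$ shows that their number is $\mu-N$.

The normalized oscillators with $k$ apparent singularities form a constructible family, since their exponents and the orders of their poles are bounded. By Lemma \ref{lem:finite} below, its dimension is at most $\mu-N+k$. The datum depends holomorphically on the oscillator, and the framing adds $n-1$ parameters. For $k<N$ the total is less than $\dim\M$.
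\end{proof}

\begin{Lem}\label{lem:exist}
There is a smooth Boutroux curve of type $f$ with rationally independent periods.
\end{Lem}
\begin{proof}
By scaling, it is enough to find a smooth curve whose periods are real and rationally independent. We start from the curve parametrized by the monic Chebyshev polynomials $x=T_n(s)$, $y=T_m(s)$. It has $g$ nodes, each of them the image of two real parameters $s_j,s_j'$.

Let $A_j$ be the periods of the vanishing cycles of nearby curves. The derivative of $A_j$ along a variation $Q$ of $F$ is a nonzero multiple of the value of $Q$ at the $j$-th node. Let $Q$ be a combination of the $g$ monomials $x^iy^j$ with $ni+mj\leq2g-2$. If $Q$ vanishes at all nodes, then $Q\,dx/F_y$ is holomorphic on the $s$-sphere, so $Q=0$. Hence the $A_j$ are part of a coordinate system $(A,w)$ on the space of curves. We choose it so that $A=0$ and real $w$ give real curves. By the Picard--Lefschetz formula the remaining periods are, with suitable orientations,
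\[
B_j=-\frac1{2\pi i}A_j\log A_j+b_j(A,w),\qquad b_j(0,w)=\int_{s_j}^{s_j'}\lambda ,
\]
with $b_j$ holomorphic.

We claim that no nontrivial linear combination of the $b_j(0,w)$ is constant. Continue them over the space of pairs $x(s),y(s)$ of monic polynomials of degrees $n,m$. The quadruples $(x,y,s,s')$ with $s\neq s'$, $x(s)=x(s')$, $y(s)=y(s')$ form an irreducible variety. So the monodromy is transitive on the $2g$ ordered pairs $(s,s')$.

Fix a generic $x$ and one of its critical points $s_0$. The polynomials $y$ with $y'(s_0)=0$ separate points, as $(s-s_0)^2$ and $(s-s_0)^3$ already do. By Bertini's theorem, for a generic such $y$ there is an ordinary cusp at $s_0$, and all the other pairs $(s,s')$ are transverse solutions. Follow $y+ts$ along a small loop around $t=0$. This reverses one pair and fixes the others. By transitivity, each $b_j$ can change sign while the others stay fixed. Moreover $b_j\not\equiv0$, since it is of exact order $t^{5/2}$ near the cusp. The claim follows.

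We can thus choose real $w_1$ and $v$ such that the numbers $b_j(0,w_1)$ are rationally independent, and so are the numbers $\beta_j=\partial_vb_j(0,w_1)$. Put $w=w_1+i\e v$. All periods are real if the $A_j$ are real and
\[
A_j\log(1/|A_j|)=2\pi\im b_j(A,w),\qquad j=1,\dots,g .
\]
Near $0$, the inverse of $A\mapsto A\log(1/|A|)$ has an arbitrarily small Lipschitz constant. By contraction the system has a small solution, and $A=o(\e)$. It follows that $A_j\sim2\pi\beta_j\e/\log(1/\e)$. So the curve is smooth for small $\e>0$, and it depends analytically on $\e$.

Suppose that an integer combination $\sum(k_jB_j+l_jA_j)$ vanishes for all small $\e$. The limit $\e\to0$ gives $k_j=0$, and then the asymptotics of $A_j$ give $l_j=0$. Hence the periods are independent for all small $\e$ outside a countable set.
\end{proof}

\begin{Lem}\label{lem:finite}
Only finitely many oscillators have given apparent singularities and given polynomial parts of the coefficients.
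\end{Lem}
\begin{proof}
The set in question is constructible, so it is enough to show that it is bounded. Let $r_{jl}$ be the coefficient of $(x-a)^{-l}$ in $a_{n-j}$ at an apparent singularity $a$, where $1\leq l\leq j$. The $r_{jj}$ are determined by the exponents and take finitely many values.

Suppose that $\Lambda=\max_{a,\,l<j}|r_{jl}|^{1/(j-l)}$ tends to infinity along a sequence. We may assume that the maximum is always attained at the same $a$. Substitute $x=a+z/\Lambda$. The polynomial parts and the other poles disappear in the limit, and a subsequence converges to an equation
\[
\psi^{(n)}+\sum_{1\leq l\leq j\leq n}r_{jl}z^{-l}\psi^{(n-j)}=0
\]
which is not an Euler equation. Its solutions are entire by the maximum principle, and their Wronskian is a monomial.

This equation defines an algebraic connection on the affine line without singularities. Its slopes at infinity are less than $1$, because the coefficients vanish there. By the index formula $\dim H^0-\dim H^1={\rm rank}-{\rm irregularity}$ \cite{De}, it has an algebraic flat section. Passing to the quotient and repeating, we see that it is an extension of trivial connections. On the affine line such an extension is trivial. So all solutions are polynomials. Their Wronskian is a monomial, so their degrees and their orders at $0$ coincide. Thus they are spanned by monomials and the equation is an Euler equation, a contradiction.
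\end{proof}

\section{Concluding Remarks}

We have determined the image of the monodromy map for all simple singularities. For $y^n-x^m$ with coprime exponents, we have shown that the failure of Nevanlinna's theorem is measured by the inner modality.

The second result concerns generic data only. We do not know whether $N(n,m)$ apparent singularities suffice for every datum when $N(n,m)>0$. The argument of Section 5 does not apply there, since the periods can no longer be varied independently.

We have not described the fibres of the monodromy map. For $n=2$ they are labelled by Nevanlinna's planar graphs. The model of \cite{BR} suggests that in type $E$ the labels are the integral tropical points of the cluster variety.

\section{Appendix}

Here we state the known results used in the text.

\subsection{Stokes matrices}

We refer to \cite{Si2,Bo}. In a sector around any direction, an oscillator has a basis of solutions with
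\begin{equation}\label{eq:asym}
\log\psi_j=c_jx^\rho/\rho+o(|x|^\rho),\qquad\psi_j^{(k)}/\psi_j=(c_jx^\kappa)^k+o(|x|^{k\kappa}).
\end{equation}
These are the adapted bases of its datum. With framings given by formal solutions, the datum depends holomorphically on the coefficients.

Every datum has a basis adapted on the whole interval $[\theta,\theta+\pi/\rho]$, for $\theta$ generic, and this basis is unique up to scalars. When $\theta$ crosses a non-generic direction, the basis changes by a unipotent Stokes factor, with one free entry for each pair of functions $I_i,I_j$ which cross there. The factors of two consecutive intervals of length $\pi/\rho$ multiply bijectively onto the upper and the lower unitriangular matrices $U_+,U_-$. A full turn contains $\rho n(n-1)$ crossings. Since $\rho>1$, framed data correspond bijectively to the solutions of
\begin{equation}\label{eq:stokes}
U_+U_-S=wt .
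\end{equation}
Here $S$ is the product of the remaining Stokes factors, $w$ is a fixed permutation matrix, and $t$ is an invertible diagonal matrix.

\subsection{Simple singularities}

\begin{itemize}
\item[(S1)] The singularities of the curves in a standard family are simple \cite{AGV}. Every holomorphic deformation of a simple curve germ is induced from its standard family by area preserving changes of coordinates which depend holomorphically on the parameters \cite{CdV,Ga}. (The germ itself is brought to normal form by a rescaling and by Moser's method, applied with multiples of the Euler field.)
\item[(S2)] Let $f$ be one of our normal forms, with delta invariant $\delta$. The standard family contains a real curve whose singularities are $\delta$ real nodes with real tangents. The boundaries of the $\mu-\delta$ bounded regions which it cuts in $\R^2$ are a basis of the homology of the complex curve (A'Campo and Gusein-Zade, see \cite[vol.~II, \S4]{AGV}).
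\item[(S3)] Every holomorphic deformation of the germ $z^2dz^2$ is induced from $(z^2-a)dz^2$ by a holomorphic change of coordinate \cite{HM}.
\end{itemize}

\subsection{Cluster algebras}

A seed consists of coordinates $z_1,\dots,z_d$ on a torus and an integer $d\times\mu$ matrix $(b_{ik})$ whose upper square block is skew-symmetric. Put $\hat y_k=\prod_iz_i^{b_{ik}}$. The $k$-th mutation replaces $z_k$ by $z_k^{-1}(1+\hat y_k)\prod_{b_{ik}<0}z_i^{-b_{ik}}$, and changes the matrix by the rule of \cite{FZ}. The tori of all the seeds reached by mutations are the cluster tori. The intersection of their coordinate rings is the upper cluster algebra $\mathcal U$, and they are open subsets of ${\rm Spec}\,\mathcal U$. Assume that the matrix has rank $\mu$, a property preserved by mutation.
\begin{itemize}
\item[(C1)] $\mathcal U$ is the intersection of the coordinate rings of one cluster torus and of its $\mu$ mutations \cite{BFZ}.
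\item[(C2)] If $|b_{ik}|\leq1$ for $i,k\leq\mu$ in all seeds, the cluster algebra is of finite type \cite{FZ}. It then coincides with $\mathcal U$ \cite{BFZ}.
\item[(C3)] The translations of a cluster torus which fix all $\hat y_k$ extend to ${\rm Spec}\,\mathcal U$, and are called cluster automorphisms. In finite type, every point with trivial stabilizer in this group lies in a cluster torus \cite[Theorem 1.2]{CGSS}.
\end{itemize}

\end{document}
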